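\documentclass[reqno, a4paper, 11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\numberwithin{equation}{section}

\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem*{thm*}{Theorem}
\newtheorem*{con}{Conjecture}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title{Counting rational points on hypersurfaces by secant lines}
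\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof that a geometrically integral
hypersurface $X\subset\bfP^N$ over $\Q$, of degree $d\geq 2$, has
$O_{d,\ve,N}(B^{\dim X+\ve})$ rational points of height at most $B$.
For $d=3$ this contains Browning's theorem on cubic hypersurfaces, with
no condition on the singular locus and no dependence on the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_F\subset\bfP^{n-1}$ be the hypersurface cut out by an absolutely
irreducible form $F\in\Z[x_1,\ldots,x_n]$ of degree $d$. The height of a
rational point $x$ is $H(x):=\max_i|x_i|$, computed from coprime integer
coordinates. We are concerned with upper bounds for
$$
N_{X_F}(P):=\#\{x\in X_F(\Q):~H(x)\leq P\},
$$
and above all with the case of cubic forms. Heath-Brown
\cite[Conjecture~2]{annal} proposed the following bound, now called the
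uniform dimension growth conjecture.

\begin{con}
If $d\geq 2$, then $N_{X_F}(P)\ll_{d,\ve,n}P^{n-2+\ve}$ for every $\ve>0$.
\end{con}

The exponent $n-2$ cannot be lowered, because $X_F$ may contain a rational
linear space of dimension $n-3$. Quadrics were treated in \cite{annal}.
The determinant method then gave the conjecture for $d\geq 6$, in work of
Browning, Heath-Brown and Salberger \cite{bhs}, and for $d\geq 4$, in work
of Salberger \cite{sal23}.

Cubics proved more resistant. Let $C$ be an absolutely irreducible cubic
form, let $\|C\|$ be the largest modulus of its coefficients, and let
$s(C)$ be the dimension of the singular locus of $X_C$. Browning
\cite{browning} showed that
\begin{equation}\label{eq:browning}
N_{X_C}(P)\ll_{\ve,n}\|C\|^{\theta}P^{n-2+\ve}
\quad\mbox{if $n\geq 6+s(C)$},
\end{equation}
for some positive $\theta=O_n(1)$. His proof uses the circle method with a
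Kloosterman refinement, together with Weyl differencing, Deligne-type
bounds for exponential sums, and Pila's estimate for integer points.
Salberger obtained the exponent $n-2+\ve$ for all cubics with a constant
depending on $C$ \cite[Theorem~0.1]{sal23}, and the exponent $n-2+1/7+\ve$
uniformly \cite{sal15}. A recent preprint of Huang and Liu \cite{hl} gives
the uniform conjecture for cubics, over any number field. It runs to more
than 160 pages, and combines determinant and differencing estimates with a
case analysis of the singular locus.

We will prove \eqref{eq:browning} with no exponential sums and no
determinant method. The argument is an induction that involves all degrees
at once, and it yields the whole conjecture.

\begin{thm*}
Let $F\in\Z[x_1,\ldots,x_n]$ be an absolutely irreducible form of degree
$d\geq 2$. For all $\ve>0$ and $P\geq 1$ we have
$$
N_{X_F}(P)\ll_{d,\ve,n}P^{n-2+\ve}.
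$$
In particular \eqref{eq:browning} holds for every $\theta\geq 0$, whatever
the value of $s(C)$.
\end{thm*}

In view of \cite{hl,sal23}, our contribution is the proof rather than the
statement. The main observation is the following. If two points of height
about $P$ are congruent modulo a prime $p\gg P$, then the line joining
them has height $O(P)$. But a point of height about $P$ lies on only
$O(P)$ such lines. Unless one of these lines is contained in $X_F$, the
point is therefore alone in its residue class for all but $O(P)$ of these
primes. Hence the number of such points is $O(\#X_F(\F_p))=O(p^{n-2})$, for
some $p\ll P\log P$. The remaining points lie on lines of small height in
$X_F$. Each of these lines carries smaller rational points, and this
allows us to pass to a smaller value of $P$.

Several of the ingredients are old. Counting the primes modulo which two
points collide is the principle of Gallagher's larger sieve
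\cite{gallagher}, of which Zywina \cite{zywina} gives a projective
version. The step that appears to be new is to sort the collisions by
secant line. The use of reduced bases to count points on lines goes back
at least to \cite{annal}, and the passage from varieties to hypersurfaces
by projection is used in \cite{bhs}. Our geometric input,
Proposition~\ref{pro:segre}, is a form of B.~Segre's theorem on varieties
with many lines \cite{rogora,segre}. We include proofs of the versions
that we need.

\begin{notat}
We put $|\x|:=\max_i|x_i|$. Implied constants may depend on $d$, $n$ and
$\ve$, and on nothing else unless this is indicated. A quantity is
\emph{bounded} if it is bounded in terms of $d$ and $n$. From now on we
work with affine cones in $\CC^n$, and \emph{all dimensions are affine}
unless stated otherwise. Thus $X:=\{\x\in\CC^n:F(\x)=0\}$ has dimension
$n-1$. By a \emph{line} we mean a rational line of $\bfP^{n-1}$, that is,
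a two-dimensional subspace $L\subset\CC^n$ spanned by integer vectors. Its
height is $H(L):=\max_{i,j}|u_iv_j-u_jv_i|$, where $\bu,\bv$ is any basis
of the lattice $L\cap\Z^n$.
\end{notat}

\section{Preliminaries}\label{s:prelim}

For $Z\subseteq\CC^n$ and $P\geq 1$ let
$$
M(Z;P):=\#\{\x\in Z\cap\Z^n:~|\x|\leq P\}.
$$
If $Z$ is an irreducible variety of dimension $k$, then
\begin{equation}\label{eq:trivial}
M(Z;P)\leq(\deg Z)(2P+1)^k.
\end{equation}
This familiar bound follows by induction on $k$: fix the value of a
coordinate that is not constant on $Z$, and apply B\'ezout's theorem.
B\'ezout's theorem also shows that a set defined by polynomials of bounded
degree has a bounded number of irreducible components, each of bounded
degree. Moreover, if $Z$ and the polynomial $G$ have bounded degree, and
$G$ does not vanish identically on $Z$, then it combines with
\eqref{eq:trivial} to give
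\begin{equation}\label{eq:cut}
M(Z\cap\{G=0\};P)\ll P^{k-1}.
\end{equation}

Since $N_{X_F}(P)\leq M(X;P)$, the theorem is a consequence of the
following assertion.
\begin{itemize}
\item[$(\mathrm{D}_n)$]
For every $d\geq 2$, every $\ve>0$ and every irreducible form
$F\in\CC[x_1,\ldots,x_n]$ of degree $d$, we have
$M(X;P)\ll P^{n-2+\ve}$ for all $P\geq 1$.
\end{itemize}
We will derive it from an inequality that compares $M(X;P)$ with the same
count in smaller boxes.

\begin{pro}\label{pro:main}
Assume $(\mathrm{D}_m)$ for all $m<n$, and let $F\in\Z[x_1,\ldots,x_n]$ be
an absolutely irreducible form of degree $d\geq 3$. There is a constant
$c=c(d,n)\geq 1$ such that, for all $\ve>0$, $K\geq c$ and $P\geq 1$,
$$
M(X;P)\ll (KP)^{n-2+\ve}
+\sum_{V\leq cP/K}\Big(\frac{P}{V}\Big)^{n-2+\ve/2}M(X;cV).
$$
Here $V$ runs over $1,2,4,\ldots$, and the implied constant does not
depend on $K$.
\end{pro}

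The first term accounts for the points that lie on no line $L\subset X$ of
height at most $P/K$. These are counted in \S\ref{s:sieve}. In
\S\ref{s:lines} we describe the lines through a general point of $X$, and
in \S\ref{s:final} we use this description to count the other points.

Let us first deduce $(\mathrm{D}_n)$ from Proposition~\ref{pro:main}, by
induction on $n$. The assertion is empty for $n\leq 2$, so let $n\geq 3$.
Write $F=\sum_i\omega_iF_i$, with non-zero rational forms $F_i$ of degree
$d$ and with $\omega_i\in\CC$ linearly independent over $\Q$. Every integer
zero of $F$ is a zero of $F_1$. If $F_1$ is not proportional to $F$, then
\eqref{eq:cut} gives $M(X;P)\ll P^{n-2}$. Hence we may suppose that $F$ has
integer coefficients.

Suppose that $d\geq 3$. Fix $P_0\geq 1$ and consider the finite quantity
$$
A:=\sup_{1\leq P\leq P_0}\frac{M(X;P)}{P^{n-2+\ve}}.
$$
If $K\geq c^2$ and $P\leq P_0$, then every $V$ in
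Proposition~\ref{pro:main} satisfies $cV\leq P_0$, and so
$M(X;cV)\ll AV^{n-2+\ve}$. Summing the geometric series, we find that
$$
A\ll K^{n-2+\ve}+K^{-\ve/2}A.
$$
On choosing $K$ large enough in terms of $d$, $n$ and $\ve$, we obtain
$A\ll 1$. As $P_0$ was arbitrary, this is the required bound.

The case $d=2$ is \cite[Theorem~2]{annal}. For completeness we recall the
usual argument with the divisor function, which can also be found in
\cite[Lemma~2.2]{hl}. If the points counted by $M(X;P)$ are zeros of a
quadratic form that is not proportional to $F$, then \eqref{eq:cut}
suffices. If not, Cramer's rule allows us to scale $F$ so that its
coefficients are integers of size $\ll P^{O(1)}$. After a non-singular
linear substitution with bounded integer coefficients, we may assume that
$F(x_1,x_2,0,\ldots,0)$ has non-zero discriminant $D$ and a non-zero
coefficient of $x_1^2$. Completing the square twice turns $F=0$ into
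$$
s^2-Dt^2=Q(x_3,\ldots,x_n).
$$
Here $s,t\ll P^{O(1)}$ are integers which, together with $x_3,\ldots,x_n$,
determine $\x$. The integral quadratic form $Q$ is not zero, since $F$ has
rank at least $3$. There are $O(P^{n-3})$ choices of $x_3,\ldots,x_n$ with
$Q=0$, and each gives $O(P)$ solutions. Each of the other $O(P^{n-2})$
choices gives $O(P^\ve)$ solutions. Indeed, it is classical that for
non-zero integers $D,N$ the equation $s^2-Dt^2=N$ has
$O_\ve((|DN|T)^\ve)$ integer solutions with $|s|,|t|\leq T$ (see
\cite[Lemma~3.5]{vw}). This completes the induction.

\section{Points off the lines: reduction modulo primes}\label{s:sieve}

For the rest of the paper $F$ is as in Proposition~\ref{pro:main}. Thus
$n\geq 3$, and we may assume that the coefficients of $F$ are coprime.

\begin{pro}\label{pro:sieve}
Let $K,P\geq 1$. The number of $\x\in X\cap\Z^n$ with $|\x|\leq P$ that
lie on no line $L\subset X$ with $H(L)\leq P/K$ is $O((KP)^{n-2+\ve})$.
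\end{pro}

The proof rests on a count of the lines through a point.

\begin{lem}\label{lem:pencil}
Let $\x\in\Z^n$ be primitive, with $B/2<|\x|\leq B$. Then at most
$4^{n-1}B$ lines of height at most $B$ contain $\x$.
\end{lem}

\begin{proof}
We may suppose that $|x_1|=|\x|$. Given such a line $L$, extend $\x$ to a
basis $\x,\y$ of $L\cap\Z^n$. By subtracting a multiple of $\x$ from $\y$
we arrange that $0\leq y_1<|x_1|$, which leaves at most $B$ values of
$y_1$. For $i\geq 2$ the inequality $|x_1y_i-x_iy_1|\leq B$ gives
$|y_i-x_iy_1/x_1|<2$, which leaves at most four values of $y_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:sieve}]
Let $1\leq B\leq P$. Let $\cA_B$ be the set of $x\in X_F(\Q)$ with
$B/2<H(x)\leq B$ that lie on no line $L\subset X$ with $H(L)\leq P/K$. Call
a prime $p>2KB$ \emph{bad} for $x\in\cA_B$ if some other point
$x'\in\cA_B$ has the same image as $x$ in $\bfP^{n-1}(\F_p)$. We claim that
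each $x$ has at most $J:=\lceil 4^{n-1}dB\rceil$ bad primes.

To see this, let $p$ and $x'$ be as above, and let $L$ be the line through
$x$ and $x'$. Represent these points by primitive vectors $\x,\x'$, and
extend $\x$ to a basis $\x,\y$ of $L\cap\Z^n$. Then $\x'=a\x+b\y$ for
integers $a,b$ with $b\neq 0$. The vectors $\x,\y$ are independent modulo
$p$, because they generate all the integer points of $L$. Hence $p\mid b$.
On the other hand,
$$
|b|H(L)=\max_{i,j}|x_ix_j'-x_jx_i'|\leq 2B^2.
$$
It follows that $H(L)\leq B/K\leq P/K$, so that $L$ is not contained in
$X$. Now fix $x$. By Lemma~\ref{lem:pencil} there are at most $4^{n-1}B$
possibilities for $L$. Each $L$ meets $X_F$ in at most $d$ points, one of
which is $x'$. Finally $x'$ determines $p$, since the integer
$|b|\leq 2B^2$ has at most one prime factor exceeding $2B$. This proves
the claim.

Consider the first $2J$ primes exceeding $2KB$. By Chebyshev's estimate
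they are all $O(KB\log 2KB)$. By the claim, one of them, say $p$, is bad
for at most half of the points of $\cA_B$. The other points have distinct
images in $\bfP^{n-1}(\F_p)$, and these images are zeros of $F$. A non-zero
form of degree $d$ has at most $dp^{n-1}$ zeros in $\F_p^n$, and therefore
$$
\#\cA_B\leq\frac{2dp^{n-1}}{p-1}\ll(KB)^{n-2+\ve}.
$$
A point of $\cA_B$ is represented by $O(P/B)$ integer vectors with
$|\x|\leq P$. Since $n-3+\ve>0$, the proposition follows on summing over
$B=P,P/2,P/4,\ldots$.
\end{proof}

\section{Lines through a general point: the Hessian}\label{s:lines}

For $\w\in X$ we define
$$
Y_\w:=\{\y\in\CC^n:~F(\w+t\y)=0\mbox{ for all $t\in\CC$}\}.
$$
This set contains every linear subspace of $X$ that passes through $\w$.
It is the cone cut out by the coefficients of $t,t^2,\ldots,t^d$ in
$F(\w+t\y)$, and so it has a bounded number of irreducible components,
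each a cone of bounded degree. Among these coefficients are
$$
\ell_\w(\y):=\nabla F(\w)\cdot\y,\qquad
q_\w(\y):=\tfrac12\y^{T}\bH(\w)\y,\qquad F(\y),
$$
where $\bH$ is the Hessian matrix of $F$. The next result is the reason
for excluding quadrics from Proposition~\ref{pro:main}.

\begin{pro}\label{pro:segre}
There is a form $G\in\CC[x_1,\ldots,x_n]$ of bounded degree, not vanishing
identically on $X$, with the following property. If $\w\in X$ and
$G(\w)\neq 0$, then every irreducible component of $Y_\w$ is either a
linear subspace or has dimension at most $n-3$.
\end{pro}

\begin{proof}
Let $r$ be the largest rank of $\bH$ on $X$. Let $G_0$ be the product of an
$r\times r$ minor of $\bH$ and a partial derivative of $F$, neither of
which vanishes identically on $X$. Put $X^\circ:=\{\w\in X:G_0(\w)\neq 0\}$.

For $\w\in X^\circ$ the tangent space to $X$ is the hyperplane
$T_\w:=\{\ell_\w=0\}$. Euler's identity $\bH(\w)\w=(d-1)\nabla F(\w)$ shows
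that $T_\w$ is the orthogonal space of $\w$ for the bilinear form
$\bH(\w)$, and that $\w\notin\ker\bH(\w)$. Also $T_\w$ contains both $\w$
and $\ker\bH(\w)$. Hence the linear map $\bH(\w)$ has rank $r-1$ on $T_\w$.
The restriction of $q_\w$ to $T_\w$ has radical $\CC\w\oplus\ker\bH(\w)$,
and so has rank $r-2$.

The first of these facts says that the map $\nabla F:X^\circ\to\CC^n$ has
differential of rank $r-1$. Its image is stable under non-zero scalars.
Thus the hyperplanes $T_\w$, for $\w\in X^\circ$, form an irreducible
constructible subset $\Omega$ of the dual projective space, of projective
dimension $r-2$. Since $\w\in T_\w$ and $X$ is not a hyperplane, $\Omega$
is not a point. Hence $r\geq 3$.

Suppose that $r\leq 4$. For $\w\in X^\circ$ the form $q_\w$ has rank $1$ or
$2$ on $T_\w$, so that $Y_\w$ lies in a union of at most two linear
subspaces of dimension $n-2$. A component of $Y_\w$ is either one of these
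or has smaller dimension. We may therefore take $G=G_0$.

Suppose now that $r\geq 5$, and let $\Pi\subset\CC^n$ be a general subspace
of dimension $3$. By Bertini's theorem, $F|_\Pi$ is irreducible of degree
$d$. The hyperplanes containing $\Pi$ form a general linear space of
codimension $3$ in the dual projective space, and this meets $\Omega$
because $r-2\geq 3$. Thus $\Pi\subset T_\z$ for some $\z\in X^\circ$. The
quadric $S:=\{\ell_\z=q_\z=0\}$ has dimension $n-2$, and it is irreducible
since its rank is at least $3$. We have $S\cap\Pi=\{q_\z|_\Pi=0\}$. If $F$
vanished on $S$, then $F|_\Pi$ would be zero or would have a factor of
degree $1$ or $2$, which is impossible for $d\geq 3$. It follows that
$\dim(S\cap X)=n-3$.

We can now choose a subspace $\Pi'$ of dimension $3$ that meets the cone
$S\cap X$ only in the origin. Fix coordinates on $\Pi'$, and let $G(\w)$ be
the resultant of the three ternary forms obtained by restricting
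$\ell_\w$, $q_\w$ and $F$ to $\Pi'$. This is a form of bounded degree in
$\w$, and $G(\z)\neq 0$. Whenever $\w\in X$ and $G(\w)\neq 0$ we have
$Y_\w\cap\Pi'=\{\mathbf{0}\}$, whence $\dim Y_\w\leq n-3$.
\end{proof}

\section{Proof of Proposition \ref{pro:main}}\label{s:final}

Two further lemmas are needed. The first extends the induction hypothesis
to cones of higher codimension.

\begin{lem}\label{lem:project}
Assume $(\mathrm{D}_m)$ for all $m<n$. Let $Z\subset\CC^n$ be an
irreducible cone of bounded degree and of dimension $k\leq n-2$, which is
not a linear subspace. Then $M(Z;T)\ll T^{k-1+\ve}$ for all $T\geq 1$.
\end{lem}

\begin{proof}
Renumber the coordinates so that $x_1,\ldots,x_k$ are algebraically
independent on $Z$. For $j>k$, project $Z$ to the coordinates
$x_1,\ldots,x_k,x_j$. The closure of the image is a hypersurface $F_j=0$,
where $F_j$ is an irreducible form that involves $x_j$ and has degree at
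most $\deg Z$. If every $F_j$ were linear, then $Z$ would lie in a linear
subspace of dimension $k$, and so would equal it. We may therefore suppose
that $\deg F_{k+1}\geq 2$.

Let $E(x_1,\ldots,x_k)$ be the product of the leading coefficients of the
$F_j$, each viewed as a polynomial in $x_j$. By \eqref{eq:cut}, the points
with $E=0$ contribute $O(T^{k-1})$. Any other point is determined, up to
$O(1)$ possibilities, by the zero $(x_1,\ldots,x_{k+1})$ of $F_{k+1}$. The
lemma now follows from $(\mathrm{D}_{k+1})$.
\end{proof}

The second lemma shrinks the box inside a linear space, while avoiding the
zeros of a given form.

\begin{lem}\label{lem:shrink}
Let $Z\subseteq\CC^n$ be a linear subspace of dimension $k$, let $\Phi$ be
a form of degree $e$, and let $1\leq V\leq P$. Suppose that there are
$\bu,\bv\in Z\cap\Z^n$ with $|\bu|,|\bv|\leq V$, on whose span $\Phi$ does
not vanish identically. Then
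$$
M(Z;P)\ll_e\Big(\frac{P}{V}\Big)^k
\#\{\w\in Z\cap\Z^n:~|\w|\leq(e+1)^2V,~\Phi(\w)\neq 0\}.
$$
\end{lem}

\begin{proof}
The real points of $Z$ with $|\x|\leq P$ can be covered by $O((P/V)^k)$
sets of diameter at most $V$. On subtracting one integer point of such a
set from the others, we see that it has at most $M(Z;V)$ integer points.
Hence $M(Z;P)\ll(P/V)^kM(Z;V)$.

Since $\Phi$ is homogeneous, the polynomial $\Phi(\bv+t\bu)$ is not zero.
So there is an integer $0\leq i\leq e$ such that $\z:=\bv+i\bu$ satisfies
$\Phi(\z)\neq 0$. For each $\y$ counted by $M(Z;V)$, the polynomial
$\Phi(\y+t\z)$ has leading term $\Phi(\z)t^e$. So there is an integer
$0\leq j\leq e$ such that $\w:=\y+j\z$ satisfies $\Phi(\w)\neq 0$. We have
$|\w|\leq(e+1)^2V$, and each $\w$ arises from at most $e+1$ vectors $\y$.
\end{proof}

We turn to Proposition~\ref{pro:main}. Let $G$ be the form given by
Proposition~\ref{pro:segre}, and let $\cL$ be the set of lines
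$L\subset X$ with $H(L)\leq P/K$ on which $G$ does not vanish identically.
A point counted by $M(X;P)$ that lies on no line of $\cL$ is either a zero
of $G$ or is counted in Proposition~\ref{pro:sieve}. By that proposition
and \eqref{eq:cut}, there are $O((KP)^{n-2+\ve})$ such points.

For each $L\in\cL$ choose a reduced basis $\bu_L,\bv_L$ of $L\cap\Z^n$, so
that $|\bu_L|\leq|\bv_L|$ and $|\bu_L||\bv_L|\ll_n H(L)$. For
$V=1,2,4,\ldots$, let $\cL_V$ be the set of $L\in\cL$ with
$V/2<|\bv_L|\leq V$. Take $c=c(d,n)$ so large that $c\geq(\deg G+2)^2$ and
that $|\bu_L|V\leq cH(L)$ for all $L\in\cL_V$. Since $K\geq c$, every
$L\in\cL_V$ then satisfies
\begin{equation}\label{eq:sizes}
V\leq cP/K\leq P,\qquad |\bu_L|\leq P/V.
\end{equation}
It remains to prove, for each $V\leq cP/K$, that
\begin{equation}\label{eq:goal}
M\Big(\bigcup_{L\in\cL_V}L;P\Big)
\ll\Big(\frac{P}{V}\Big)^{n-2+\ve/2}\#\cW,
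\end{equation}
where
$$
\cW:=\{\w\in X\cap\Z^n:~|\w|\leq cV,~G(\w)\neq 0\}.
$$
Call a line \emph{flat} if it lies in a complex linear subspace of $X$ of
dimension at least $n-3$. We treat the flat lines and the others
separately.

\subsection{Flat lines}

For each flat $L\in\cL_V$ choose a maximal linear subspace of $X$ that
contains $L$ and has dimension at least $n-3$. Let $\cZ$ be the set of
subspaces chosen. They have dimension at most $n-2$, since $X$ is not a
hyperplane. Lemma~\ref{lem:shrink}, with $\Phi=G$, shows that the flat
lines contribute at most
$$
\sum_{Z\in\cZ}M(Z;P)\ll\Big(\frac{P}{V}\Big)^{n-2}
\sum_{\w\in\cW}\#\{Z\in\cZ:~\w\in Z\}.
$$
Let $\w\in\cW$ and $Z\in\cZ$, with $\w\in Z$. Then $Z$ lies in an
irreducible component $Z'$ of $Y_\w$, and $Z'\subseteq X$. If $Z'$ is
linear, then $Z=Z'$ by maximality. If $\dim Z'\leq n-3$, then $Z=Z'$ by
comparing dimensions. By Proposition~\ref{pro:segre} there is no other
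case, so that $Z$ is one of the $O(1)$ components of $Y_\w$. The
contribution is therefore $O((P/V)^{n-2}\#\cW)$.

\subsection{The remaining lines}

Let $\cL_V'$ be the set of lines in $\cL_V$ that are not flat. For
$L\in\cL_V'$ choose a linear form $\lambda$ with $\lambda(\bu_L)=0$ and
$\lambda(\bv_L)\neq 0$. Applying Lemma~\ref{lem:shrink} with $Z=L$ and
$\Phi=\lambda G$, we obtain
$$
\sum_{L\in\cL_V'}M(L;P)\ll\Big(\frac{P}{V}\Big)^{2}
\sum_{\w\in\cW}\#\{L\in\cL_V':~\w\in L,~\w\notin\CC\bu_L\}.
$$
Fix $\w\in\cW$. A line counted on the right is spanned by $\w$ and $\bu_L$,
so it is enough to count the vectors $\bu_L$. The line lies in an
irreducible component $Z$ of $Y_\w$, and as it is not flat, $Z$ is not a
linear subspace of dimension at least $n-3$. By
Proposition~\ref{pro:segre}, either $\dim Z\leq n-4$, or $Z$ is non-linear
of dimension $n-3$. Using \eqref{eq:trivial} in the first case and
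Lemma~\ref{lem:project} in the second, we find that
$$
M(Z;P/V)\ll(P/V)^{n-4+\ve/2}.
$$
By \eqref{eq:sizes} the vector $\bu_L$ is counted here, and there are
$O(1)$ choices of $Z$. Hence the lines of $\cL_V'$ contribute
$O((P/V)^{n-2+\ve/2}\#\cW)$. This proves \eqref{eq:goal}. Since
$\#\cW\leq M(X;cV)$, Proposition~\ref{pro:main} follows, and with it the
theorem.

\begin{thebibliography}{99}

\bibitem{browning}
T.D. Browning, Counting rational points on cubic hypersurfaces.
\emph{Mathematika} \textbf{54} (2007), 93--112.

\bibitem{bhs}
T.D. Browning, D.R. Heath-Brown and P. Salberger, Counting rational points
on algebraic varieties. \emph{Duke Math. J.} \textbf{132} (2006), 545--578.

\bibitem{gallagher}
P.X. Gallagher, A larger sieve. \emph{Acta Arith.} \textbf{18} (1971),
77--81.

\bibitem{annal}
D.R. Heath-Brown, The density of rational points on curves and surfaces.
\emph{Ann. of Math.} \textbf{155} (2002), 553--595.

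\bibitem{hl}
J. Huang and C. Liu, The dimension growth conjecture in degree three.
Preprint, 2026, arXiv:2612.12301.

\bibitem{rogora}
E. Rogora, Varieties with many lines. \emph{Manuscripta Math.} \textbf{82}
(1994), 207--226.

\bibitem{sal15}
P. Salberger, Uniform bounds for rational points on cubic hypersurfaces.
\emph{Arithmetic and geometry}, 401--421, Cambridge Univ. Press, 2015.

\bibitem{sal23}
P. Salberger, Counting rational points on projective varieties.
\emph{Proc. London Math. Soc.} \textbf{126} (2023), 1092--1133.

\bibitem{segre}
B. Segre, Sulle $V_n$ contenenti pi\`u di $\infty^{n-k}$ $S_k$, I, II.
\emph{Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Nat.} \textbf{5}
(1948), 193--197, 275--280.

\bibitem{vw}
R.C. Vaughan and T.D. Wooley, Further improvements in Waring's problem.
\emph{Acta Math.} \textbf{174} (1995), 147--240.

\bibitem{zywina}
D. Zywina, Hilbert's irreducibility theorem and the larger sieve.
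Preprint, 2010, arXiv:1011.6465.

\end{thebibliography}

\end{document}
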